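\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
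\DeclareMathOperator{\Proj}{Proj}

\title[Rational maps]{Rational maps from a very general complete intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a smooth projective variety with $h^1(P,\cO_P)=0$, and $H$ a very ample divisor. Let $X\subset P$ be a very general complete intersection of dimension at least two, cut out by members of $|d_iH|$ with $d_i\ge2$ and $\sum d_i\ge\dim P+2$. We prove that a dominant rational map from $X$ to a variety with a good minimal model is birational or extends to $P$. This settles the conjecture of Guerra and Pirola in every dimension and degree: a very general hypersurface of general type dominates no other variety of general type. Together with the recent abundance theorem, it shows that every non-birational image of a very general complete intersection of general type in projective space is rationally connected.
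\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\C$.

Up to birational equivalence, a variety of general type dominates only finitely many varieties of general type (see Maehara \cite{Ma} and Hacon--M\textsuperscript{c}Kernan \cite{HM06}). This theorem does not say what the targets are. When the source is very general in its moduli, one expects only the evident ones. The basic case is the following.

\begin{conjecture}\label{conj}
Let $X\subset\bP^{n+1}$ be a very general hypersurface of degree $d\ge n+3$. If $f:X\rat Y$ is dominant and generically finite of degree at least two, then:
\begin{enumerate}
\item {\rm(Guerra--Pirola \cite{GP})} $Y$ is not of general type.
\item {\rm(Lee--Luo--Zhang \cite[Conjecture 5.1]{LLZ})} $Y$ is rationally connected.
\end{enumerate}
\end{conjecture}

Hodge theory gives $p_g(Y)=0$, which settles the case of curves. For $n=2$, Guerra and Pirola proved (1) when $d\le11$, and Lee and Pirola \cite{LP} proved (2) in all degrees. Some complete intersection surfaces in $\bP^4$ are treated in \cite{CCR}. The method is to bound the number of moduli of surfaces with $p_g=0$, and no analogous bound is available in higher dimensions. For $n\ge3$, the results of Amerik \cite{Am} and of Lee, Luo and Zhang concern morphisms. In particular, by \cite[Theorem 1.2]{LLZ}, the normal target of a surjective morphism of sufficiently large degree is a klt Fano variety.

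Our main result is a Lefschetz theorem for rational maps. It puts no condition on the degree or the indeterminacy of the map.

\begin{theorem}\label{main}
Let $P$ be a smooth projective variety of dimension $N$, and $H$ a very ample divisor. Let $X\subset P$ be the intersection of very general members of $|d_1H|,\dots,|d_cH|$, where
$$n:=N-c\ge2,\qquad d_i\ge2,\qquad d_1+\dots+d_c\ge N+2.$$
Let $f:X\rat Y$ be a dominant rational map to a smooth projective variety which has a good minimal model. Assume that $h^1(P,\cO_P)=0$ or that $Y$ is of general type. Then $f$ is birational, or $f$ extends to a rational map $P\rat Y$.
\end{theorem}

Good minimal models exist for varieties of general type \cite{BCHM} and for non-uniruled varieties of dimension at most three. By \cite{BDPP} and the 2026 preprints \cite{O1,O2} on minimal models and abundance, they exist for all non-uniruled varieties.

\begin{corollary}\label{cor}
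Let $X\subset P$ be as in Theorem \ref{main}, with $P$ rationally connected. Let $f:X\rat Y$ be a dominant non-birational map with $\dim Y>0$. Then:
\begin{enumerate}
\item $Y$ has no good minimal model. In particular, it is not of general type.
\item $Y$ is rationally connected. (For $\dim Y\ge4$ this uses \cite{O1,O2}.)
\end{enumerate}
Taking $P=\bP^{n+1}$ gives the two parts of Conjecture \ref{conj}.
\end{corollary}

\begin{remark}
$ $
\begin{enumerate}
\item For $P=\bP^N$, the inequality $\sum d_i\ge N+2$ says exactly that $X$ is of general type. So every multidegree of general type is covered.
\item The preprints \cite{O1,O2} are used only in Corollary \ref{cor} (2) with $\dim Y\ge4$. Theorem \ref{main}, Conjecture \ref{conj} (1) in all dimensions, and Conjecture \ref{conj} (2) for threefolds are proved without them.
\end{enumerate}
\end{remark}

Here is the plan when $f$ is generically finite. We spread $f$ out over a cover $S$ of the parameter space, and follow the canonical model of $Y$ as $X$ breaks into a hyperplane section $X'$ and a residual part $X''$. If the limit of the canonical model were reducible, it would detect the singular locus of every smoothing of $X'\cup X''$, and this would force $f$ to be birational (Proposition \ref{irr}). We know nothing about the ramification of $S$, but Bertini's connectedness theorem is enough to show that $X'$ dominates the limit (Proposition \ref{dom}). We then break all the equations into linear factors. Each factor determines the limit, and this implies that $Y$ does not vary with $X$ (Proposition \ref{iso}). For hypersurfaces in $\bP^{n+1}$ this ends the proof, since $X'=\bP^n$ then dominates $Y$.

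Several ingredients have earlier sources. Rigidity is deduced from semipositivity as in \cite{Ma}. Degenerations into two components, and the singular locus of their total space, were used by Chen \cite{Ch} to study rational self-maps of Calabi--Yau manifolds. The function $a_v$ below is the weight function of Musta\c{t}\u{a}--Nicaise \cite{MN}. Lemma \ref{rigid} is a variant for rational maps of the rigidity theorem of Hwang--Kebekus--Peternell \cite{HKP}.

\section{Preliminary results}

\begin{setup}{\bf Terminology and Notation.}
We follow \cite{Ko13} for klt, lc and slc singularities, lc places and adjunction. A \emph{good minimal model} of $Y$ is a projective variety birational to $Y$, with canonical singularities and semiample canonical divisor. A map $X\rat Y$ \emph{extends} to $P$ if it is the restriction of a map $P\rat Y$ defined at the generic point of $X$.

Put $\bT=\prod_i|d_iH|$, and let $X_F\subset P$ be the zero scheme of $F=(F_1,\dots,F_c)\in\bT$. Fix a countable algebraically closed field $k\subset\C$ over which $(P,H)$ is defined. We call $F$ \emph{very general} if it lies in no proper closed subset defined over $k$. A \emph{$j$-line} is a line in $\bT$ along which only $F_j$ varies. The $F_i$ with $i\ne j$ cut out a subscheme denoted by $M$, and fixing them gives a slice $\bT_M\cong|d_jH|$ of $\bT$.

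All valuations are divisorial. For a rational $r$-canonical form $\theta$, put
$$a_v(\theta)=1+\tfrac1r\ord_v\theta .$$
If $a_v(\theta)\ge0$, the residue $\Res_v\theta$ is an $r$-canonical form of the residue field. It is nonzero exactly when $a_v(\theta)=0$. Let $L\subset K$ be a finite extension of function fields, and $w$ a valuation of $L$. We use three standard facts.
\begin{enumerate}[label=(V\arabic*)]
\item If $v|_L=ew$ and $\theta$ is defined over $L$, then $a_v(\theta)=e\,a_w(\theta)$. If this number is nonnegative, then $\Res_v\theta=e^r\Res_w\theta$.
\item If $r=1$ and $a_v(\theta)\ge0$ for all $v$ over $w$, then $\Res_w\Tr\theta=\sum_{v|w}\Tr\Res_v\theta$.
\item Let $(Z,\Delta)$ be lc and $\theta$ a section of the Cartier divisor $r(K_Z+\Delta)$. Then $a_v(\theta)\ge0$ for every $v$ with a centre on $Z$. Equality holds if and only if $v$ is an lc place and $\theta$ does not vanish identically on its centre.
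\end{enumerate}
For (V1) and (V2), write forms in terms of $dy/y\wedge dz_1\wedge\dots\wedge dz_m$, where $y$ is a uniformizer of $w$ and the $z_i$ give a transcendence basis of its residue field.

A flat morphism $q:\cY\to S$ to a smooth variety is \emph{locally stable} if $K_{\cY/S}$ is $\Q$-Cartier and the fibres are slc. Equivalently, $(\cY,q^*\Delta)$ is slc for every snc divisor $\Delta$. This property is preserved by base change and by the relative minimal model program. If the general fibre is klt, then so is $\cY$. For flat Gorenstein morphisms, local stability is an open condition on the source. See \cite[Chapter 4, especially 4.54--4.57]{Ko23}.

Finally, on a projective variety of dimension $m$, a nef class $\lambda$ is numerically trivial as soon as $\lambda\cdot A^{m-1}=0$ for some nef and big $A$.
\end{setup}

\begin{lemma}\label{conn}
Let $\pi:S\to U$ be a generically finite surjective morphism of projective varieties, with $U$ smooth.
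\begin{enumerate}
\item For any irreducible variety $Z$ over $U$, each connected component of $Z\times_US$ maps onto $Z$.
\item If $\Gamma\subset U$ is an irreducible curve and $u\in\Gamma$, each connected component of $\pi^{-1}(u)$ meets an irreducible curve dominating $\Gamma$.
\item If $U$ is a projective space, the preimage of every line is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S\to B\to U$ be the Stein factorization. Since $U$ is smooth, every irreducible component of $Z\times_UB$ has dimension at least $\dim Z$. It is finite over $Z$, so it maps onto $Z$. This gives (1) and (2). For (3), see \cite[Theorem 3.3.3]{Laz}.
\end{proof}

\begin{lemma}\label{defined}
Let $\phi:Z\rat Y$ be a rational map from a klt variety to a projective variety. Suppose the closure of its graph contains $(z,y)$, where $y$ lies on no rational curve. Then $\phi$ is a morphism at $z$.
\end{lemma}

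\begin{proof}
The fibre of the graph over $z$ is rationally chain connected by \cite{HM07}. So it is a point, and Zariski's main theorem applies.
\end{proof}

\begin{lemma}\label{rigid}
Let $Z$ and $Y$ be smooth projective varieties with $\kappa(Y)\ge0$, and $T$ a smooth projective curve. Let $\phi:Z\times T\rat Y$ be dominant on $Z\times\{t\}$ for general $t$. If $h^1(Z,\cO_Z)=0$ or $Y$ is of general type, then $\phi$ factors through $Z$.
\end{lemma}

\begin{proof}
For general $z$, the map $\phi$ is a morphism near $\{z\}\times T$. Put $h=\phi(z,\cdot)$ and consider
$$d\phi:h^*\Omega_Y\longrightarrow(\Omega_{Z}|_z\otimes\cO_T)\oplus\Omega_T .$$
The first component is generically injective. Also $\deg h^*K_Y\ge0$, because $h(T)$ passes through a general point of $Y$. So this degree is zero, and the first component is the inclusion of a direct summand. If $Y$ is of general type, the vanishing of the degree already makes $h$ constant.

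Suppose $h^1(Z,\cO_Z)=0$, and let $A$ be ample on $Y$. Then $\phi^*A$ extends to a line bundle $L_1\boxtimes L_2$ on $Z\times T$. Hence the class $h^*c_1(A)\in H^1(T,h^*\Omega_Y)$ dies in $H^1(T,\Omega_Z|_z\otimes\cO_T)$, and so it is zero. Its image in $H^1(T,\Omega_T)$ is $\deg h^*A$. Thus $h$ is constant.
\end{proof}

The next lemma is the usual Hodge-theoretic step (cf.~\cite{Am,GP}).

\begin{lemma}\label{hodge}
Let $X$ be as in Theorem \ref{main}, and let $R\subset H^0(X,K_X)$ be the image of $H^0(P,K_P+\sum d_iH)$. Let $f:X\rat Y$ be dominant and generically finite. If $\Tr_f$ is nonzero on $R$, then $f$ is birational.
\end{lemma}

\begin{proof}
View $X$ as a divisor in $M$, with $j=c$, and write $H^n(X,\C)=H^n(M,\C)\oplus H_{\rm van}$. Then $R\subset H_{\rm van}$. The system $R$ is very ample, because $K_P+(N+1)H$ is globally generated.

The monodromy group acts irreducibly on $H_{\rm van}$. By \cite[\S4.4]{De}, it is finite or Zariski dense in the orthogonal or symplectic group. If it were finite, the Hodge decomposition would be invariant, which is impossible as $R\ne0$. So subgroups of finite index still act irreducibly on $H_{\rm van}$, and trivially on $H^n(M,\C)$.

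Since $X$ is very general, the correspondence $f^*f_*$ spreads out over a generically finite cover of $\bT_M$. It therefore commutes with a subgroup of finite index, and acts on $H_{\rm van}$ by a scalar. On $R$ it equals $f^*\Tr_f$, so the scalar is nonzero. Thus all forms in $R$ come from $Y$, and their ratios generate $\C(X)$.
\end{proof}

\section{Limits of canonical models}

\begin{setup}\label{setup}{\bf The family.}
Let $X=X_F$ with $F$ very general, and let $f:X\rat Y$ be dominant, where $Y$ has a good minimal model and positive dimension. A field isomorphism $\C\cong\overline{\C(\bT)}$ over $k$ identifies $X$ with the geometric generic member of the universal family. So $f$ spreads out over a generically finite cover of $\bT$. Weak semistable reduction \cite{AK} and a relative good minimal model \cite{HX}, as in \cite[\S4]{Fu}, give the following data.
\begin{itemize}
\item A generically finite surjective morphism $\pi:S\to\bT$, with $S$ smooth and projective.
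\item A projective locally stable morphism $q:\cY\to S$, where $\cY$ has canonical singularities and $K_{\cY/S}$ is semiample over $S$.
\item A dominant rational map $f:\cX\rat\cY$ over $S$.
\end{itemize}
Here $p:\cX\to S^\circ$ is the family of the $X_s:=X_{\pi(s)}$, over the open set $S^\circ$ where they are reduced of dimension $n$. It is flat, and its dualizing sheaf $\omega$ is invertible. For very general $s$, the map $f_s$ is conjugate over $k$ to the original map. So it suffices to study one such $f_s$.

Let $S^g$ be the preimage of a dense open set $\bT^g$ over which $\pi$ is \'etale, $X_s$ is smooth, $Y_s$ is canonical, and $f_s$ is dominant (of degree $\deg f$, when $\dim Y=n$). A morphism $S'\to S$ from a smooth variety is \emph{admissible} if its image meets $S^g$. In that case $\cX_{S'}$ is normal, $\cY_{S'}$ is klt, and $f$ induces a dominant map between them. For general $M$, each connected component $S_M$ of $\pi^{-1}(\bT_M)$ is smooth, admissible, and generically finite and surjective over $\bT_M$.

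By \cite[Theorem 1.6 and \S4]{Fu}, the sheaves
$$W_r=q_*\cO_\cY(rK_{\cY/S})$$
are nef vector bundles and commute with base change. Fix $r_0$ such that $r_0K_{\cY/S}$ is Cartier and relatively free. From now on $r$ runs over the multiples of $r_0$. Let
$$\psi:\cY\to\cV=\Proj_S\bigoplus_rW_r .$$
The equality $\psi_*\cO_\cY=\cO_\cV$ persists under base change. Hence $\psi$ has connected fibres, and $\cV_{S'}$ is normal for admissible $S'$. The family $\cV\to S$ is flat, and its fibres $V_s$ are reduced of pure dimension $\kappa:=\kappa(Y)$. They are connected in codimension one, being limits of irreducible projective varieties.
\end{setup}

\begin{lemma}\label{crit}
Suppose that for each $j$ and $r$ there is a $j$-line $\Gamma$ such that $W_r$ has degree zero on every curve in $\pi^{-1}(\Gamma)$. Then, after replacing $S$ by a generically finite cover, we may take $\cY=Y^{\min}\times S$ in \ref{setup}, for a fixed good minimal model $Y^{\min}$.
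\end{lemma}

\begin{proof}
The class $\pi^*[\Gamma]$ is supported on $\pi^{-1}(\Gamma)$, and the $j$-lines span $N_1(\bT)$. So $\pi_*c_1(W_r)=0$. Since $\det W_r$ is nef, it is numerically trivial.

The same holds for $W_e$ with $e\ge1$ arbitrary. Otherwise, on a general complete intersection curve, $W_e$ would contain a semistable bundle of positive slope. Its $r_0$-th symmetric power would map nontrivially to $W_{er_0}$, which is nef of degree zero.

By Kawamata \cite[Theorem 1.1]{Ka}, if the geometric generic fibre has a good minimal model, then $\operatorname{Var}(q)\le\kappa(S,\det W_e)$ for some $e$. Hence $\operatorname{Var}(q)=0$, which is the assertion.
\end{proof}

\emph{Until the end of Section \ref{sec:red}, we assume $\dim Y=n$.} Pulling back forms by $f$ defines maps
$$\rho:p^*W_r\to\omega^{\otimes r}$$
on $\cX$, compatible with products. Indeed, there is no pole along a horizontal divisor, because $\cY$ is canonical. A vertical prime divisor occurs with multiplicity one in the preimage of a divisor $\{t=0\}$ of $S$. There is no pole along it by (V1) and (V3), since $(\cY,\{t=0\})$ is lc over the generic point of $\{t=0\}$.

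Let $\Bs\subset\cX$ be the common zero locus of these maps. They define a morphism $g:\cX\setminus\Bs\to\cV$. It commutes with base change, and agrees with $\psi\circ f$ after every admissible one. For a closed set $Z$, we write $g(Z)$ for the closure of $g(Z\setminus\Bs)$, which may be empty. The algebra $\bigoplus_rW_r|_s$ is reduced. So, for $Z\subset X_s$,
\begin{equation}\label{inj}
g(Z)=V_s\iff W_r|_s\to H^0(Z,\omega^{\otimes r}|_Z)\text{ is injective for all }r.
\end{equation}

\begin{proposition}\label{key}{\rm({\bf Key Proposition})}
Let $T$ be a smooth curve, $0\in T$, and $T\to S$ a morphism whose image meets $S^\circ$. Let $\cZ$ be an irreducible component of $\cX_T$, and put $\cV'=g(\cZ)\subset\cV_T$.
\begin{enumerate}
\item Suppose $\cZ$ is birational over $T$ to $Z\times T$. For each section $\sigma$ of $W_r|_T$ near $0$, the relative form $\rho(\sigma)|_\cZ$ has no pole along $Z\times\{0\}$.
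\item Suppose $0$ maps to $S^\circ$, and $X_0$ is slc along the fibre $Z_0$ of $\cZ$. Then $g(Z_0)=V'_0$ as sets.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\cZ\not\subset\Bs$. After shrinking $T$, choose an admissible smooth surface $S'\subset T\times S$ containing the graph of $T\to S$. Take coordinates $(u,t)$ at $0$ with $T=\{u=0\}$. Extend each $\sigma$ to $S'$ and put
$$\tilde\sigma=\sigma\otimes(du/u\wedge dt/t)^{\otimes r}.$$
This is a section of $r(K+\{ut=0\})$ on $\cY_{S'}$, and so is its pullback on $\cX_{S'}$.

Let $w$ be the valuation of $\C(\cY_{S'})$ below $\ord_\cZ$, so that $w(u)>0=w(t)$. Some $\rho(\sigma)$ is nonzero on $\cZ$. By (V1) and (V3), $w$ is then an lc place of $(\cY_{S'},\{ut=0\})$. Applying \cite[Corollary 1.4.3]{BCHM} to the klt pair $(\cY_{S'},(1-\varepsilon)\{u=0\})$ gives a projective birational model on which $w$ is a divisor, with no other exceptional divisor. Let $E$ be the normalization of this divisor, and $E_0=\{t=0\}\subset E$. Then $E$ maps onto $\cV'$, and $\C(\cZ)$ is a finite extension of $\C(E)$.

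Adjunction gives an lc pair $(E,\Delta+E_0)$ with $\Delta\ge0$. In particular, every component of $E_0$ is an lc place. The form $\theta=\Res_w\tilde\sigma$ is a section of $r(K_E+\Delta+E_0)$, whose zeros are pulled back from the zeros of $\sigma$ on $\cV'$. By (V1), up to a nonzero constant,
$$\theta=\rho(\sigma)|_\cZ\otimes(dt/t)^{\otimes r}.$$
Now (V3) and (V1) give $a_v(\theta)\ge0$ for every valuation $v$ of $\C(\cZ)$ over $0\in T$. This proves (1).

For (2), clearly $g(Z_0)\subset V'_0$. It remains to show that if $\sigma$ does not vanish identically on $V'_0$, then $\rho(\sigma)$ does not vanish identically on $Z_0$. For such a $\sigma$, the section $\theta$ is nonzero on some component of $E_0$. Extend its valuation to a valuation $v$ of $\C(\cZ)$. Then $a_v(\theta)=0$, and the centre of $v$ lies in $Z_0$.

The pair $(\cX_{S'},\{ut=0\})$ is lc near $Z_0$, hence so is the pair it induces on the normalization of $\cZ$. By (V3) for the latter pair, $\rho(\sigma)$ does not vanish identically on the centre of $v$.
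\end{proof}

\begin{corollary}\label{const}
$ $
\begin{enumerate}
\item If $s\in S^\circ$ and $X_s$ is slc, then $g(X_s)=V_s$.
\item Suppose $g(X_s)=V_s$ for all $s\in\pi^{-1}(F)$. Then the subspaces $W_r|_s\subset H^0(X_F,\omega^{\otimes r})$, and hence the maps $X_F\rat V_s$, are constant on each connected component of $\pi^{-1}(F)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Proposition \ref{key} (2) to an admissible curve through $s$. For (2), by \eqref{inj}, the restriction of $W_r$ to a curve in $\pi^{-1}(F)$ is a nef subbundle of a trivial bundle. It is therefore constant.
\end{proof}

\section{Reducible complete intersections and constancy of the target}\label{sec:red}

In this section $X$ is as in Theorem \ref{main}, $\dim Y=n$, and $f$ is not birational.

Fix $j$. Let $\Pi$ be the product of projective spaces parametrizing the $F_i$ for $i\ne j$, together with $\ell\in|H|$ and $Q\in|(d_j-1)H|$. It maps to $\bT$ by $F_j=\ell Q$. We write
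$$X'=M\cap\{\ell=0\},\qquad X''=M\cap\{Q=0\},\qquad D=X'\cap X''.$$

\begin{proposition}\label{irr}
Let $F$ be the image of a general point of $\Pi$. Then $V_s$ is irreducible for every $s\in\pi^{-1}(F)$.
\end{proposition}

\begin{proof}
The varieties $M$, $X'$, $X''$, $D$ are smooth and irreducible, and $\bT_M$ meets $\bT^g$. Suppose $V_s$ is reducible. By Corollary \ref{const} (1), it has exactly two components, $V'=g(X')$ and $V''=g(X'')$. They meet in dimension $\kappa-1\ge0$.

We use admissible pointed curves $(T,0)\to S$, with $0$ mapping to the connected component of $s$ in $\pi^{-1}(F)$. By Corollary \ref{const} (2), the map $X_0\rat V_0$ is the same for all of them.

\begin{claim}\label{centres}
Let $w$ be an lc place of $(\cY_T,Y_0)$, and $v$ an extension to $\C(\cX_T)$. The centre of $v$ is $X'$, $X''$ or $D$, and it is not contained in $\Bs$. Moreover $g(D)=V'\cap V''$.
\end{claim}

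Choose $\sigma$ not vanishing identically on the centre of $w$. Apply (V1) and (V3) to $\sigma\otimes(dt/t)^{\otimes r}$. We find that $v$ is an lc place of $(\cX_T,X_0)$ whose centre is not contained in $\Bs$. By inversion of adjunction, the lc centres of this pair are $X'$, $X''$ and $D$.

Let $Y'$ be the union of the components of $Y_0$ which map into $V'$, and $Y''$ the union of the others. The fibres of $\psi$ are connected, so $V'\cap V''=\psi(Y'\cap Y'')$. An intersection of lc centres is a union of lc centres \cite[Chapter 7]{Ko13}. By the first part, $V'\cap V''$ is thus a union of some of the sets $g(X')$, $g(X'')$, $g(D)$. Only the last is possible, and Claim \ref{centres} follows.

\begin{claim}\label{bir}
The map $D\rat g(D)$ is birational.
\end{claim}

Choose a dense open set $D^\circ\subset D\setminus\Bs$ such that each $x\in D^\circ$ has the following properties.
\begin{enumerate}[label=(\alph*)]
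\item Near $x$, the set $g^{-1}(V'\cap V'')$ equals $D$. Hence $g^{-1}(V')$ equals $X'$ there.
\item The fibre of $g|_D$ has dimension $n-\kappa$ at $x$.
\item The hyperplane of $\bT_M$ formed by the divisors through $x$ meets $\bT^g$.
\end{enumerate}
Conditions (a) and (b) hold generically by Claim \ref{centres}. Condition (c) excludes only finitely many points.

Suppose distinct points $x,x'\in D^\circ$ have the same image $y$. Take a general $G\in H^0(P,d_jH)$ with $G(x)=0$. Then $G(x')\ne0$. By (c) and Lemma \ref{conn} (2), we may choose $(T,0)$ to dominate the pencil spanned by $\ell Q$ and $G$. After shrinking $T$,
$$\cX_T=\{\ell Q+hG=0\}\subset M\times T,$$
where the function $h$ on $T$ vanishes only at $0$.

Near $x'$, the zero set of $\ell$ on $\cX_T$ is $X'$. By (a) and (b), cutting with $n-\kappa$ general hyperplanes through $x'$ gives an analytic germ in $\cX_T$ which is finite and surjective over the normal germ $(\cV_T,y)$. Let $\nu$ be the norm of $\ell$ from this germ. It is a holomorphic function with $\nu(y)=0$, and its zero set lies in $V'$.

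Now look near $x$. By (a), the zero set of $g^*\nu$ contains $x$ and lies in $X'$. The subset $\{Q=G=0\}$ of $M\times T$ lies in $\cX_T$, and has dimension at least $n$ at $x$. So $g^*\nu$ vanishes on a subset of it of dimension at least $n-1$. But this subset lies in $D\cap\{G=0\}$, which has dimension $n-2$. This contradiction proves Claim \ref{bir}.

We can now finish the proof of the proposition. The two claims give $\kappa=n$, so $\C(\cV_T)=\C(\cY_T)$. Choose a section of $K_P+\sum d_iH$ which is nonzero on $D$. It induces a section $\eta$ of $\omega$ on $\cX_T$, near $X_0$. By Claim \ref{centres}, $\ord_{X'}$ is the only valuation over $\ord_{V'}$. So (V2) gives
$$\Res_{V'}\Tr(dt/t\wedge\eta)=\Tr_{X'/V'}(\eta|_{X'}).$$
The form $\eta|_{X'}$ has a simple pole along the smooth divisor $D$, and no pole at any other valuation of $\C(X')$. Let $w$ be the valuation of $\C(V')$ below $\ord_D$. Its residue field is $\C(D)$, by Claim \ref{bir}. Using (V2) again,
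$$\Res_w\Tr_{X'/V'}(\eta|_{X'})=\Res_D(\eta|_{X'})\ne0 .$$
Thus $\Tr_{f_t}$ is nonzero on $R$ for general $t\in T$. This is an open condition on $S^g$, so it holds at very general points of $S$. This contradicts Lemma \ref{hodge}.
\end{proof}

Let $\Pi^*\subset\Pi$ be the open set where $X_F$ is reduced of dimension $n$ and is slc \emph{along $X'$}. It contains complete curves. Indeed, fix general $M$ and $\ell$, and let $Q$ move in a general pencil. Then $D$ moves in a Lefschetz pencil on $X'$. As $n\ge2$, every pair $(X',D)$ is lc, so $X_F$ is slc along $X'$. Every component of $X_F$ meets $X'$, so $X_F$ is reduced. We call the resulting $j$-line a \emph{split pencil}.

\begin{proposition}\label{dom}
At every point of $\Sigma:=\Pi^*\times_\bT S$ we have $g(X')=V_s$.
\end{proposition}

\begin{proof}
Let $T\to\Sigma$ be a morphism from a smooth connected curve. The varieties $X'_t$ sweep out a union $\cX'$ of components of $\cX_T$. By Proposition \ref{key} (2), $g(X'_t)$ is the fibre of $g(\cX')$ over $t$, for every $t$. Hence $\dim g(X'_t)$ is constant.

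Suppose $g(X'_t)=V_t$ for one $t$. By \eqref{inj}, no nonzero local section of $W_r|_T$ vanishes on $\cX'$. So $g(\cX')=\cV_T$, and the equality holds for all $t$. Thus both $\dim g(X')$ and the validity of the proposition are constant on each connected component of $\Sigma$.

Let $\Sigma_0$ be a connected component. It maps onto $\Pi^*$ by Lemma \ref{conn} (1). By Proposition \ref{irr}, it suffices to show that $\dim g(X')=\kappa$ on $\Sigma_0$.

Take $M$ general, and let $F_j=\ell_1\cdots\ell_{d_j}$ be a product of general sections of $H$. Write $\xi_a\in\Pi^*$ for the point with $\ell=\ell_a$ and $Q=F_j/\ell_a$. Choose $s$ with $(\xi_1,s)\in\Sigma_0$. Since $X_s$ is slc, $g(X_s)=V_s$. So $\dim g(X')=\kappa$ at $(\xi_a,s)$ for some $a$.

It remains to see that $(\xi_a,s)\in\Sigma_0$. Let $S_M$ be the component of $\pi^{-1}(\bT_M)$ through $s$, and $\Pi^*_M$ the part of $\Pi^*$ over $\bT_M$. By Lemma \ref{conn} (1), every connected component of $\Pi^*_M\times_{\bT_M}S_M$ meets the preimage of a fixed split pencil. That preimage is connected by Lemma \ref{conn} (3). So this fibre product is connected, and it contains both $(\xi_1,s)$ and $(\xi_a,s)$.
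\end{proof}

\begin{proposition}\label{iso}
After replacing $S$ by a generically finite cover, we may take $\cY=Y^{\min}\times S$.
\end{proposition}

\begin{proof}
We check the hypothesis of Lemma \ref{crit} for given $j$ and $r$. Put $m=\sum d_i-1\ge N+1$. Choose general sections $\ell_0,\dots,\ell_m$ of $H$, with divisors $H_0,\dots,H_m$. Distribute them into products $F_1,\dots,F_c$, with $\ell_0$ dividing $F_j$. Replacing $\ell_0$ by a variable $\ell$ embeds $|H|$ linearly in the $j$-th factor of $\bT$. Let
$$\Lambda=\bP\langle\ell_0,\ell_1,\dots,\ell_N\rangle\subset|H|\subset\bT .$$

Call $\ell$ \emph{mild} if the divisor of $\ell\ell_1\cdots\ell_m$ is snc along $H_i$ for some $i\ge1$. This is an open condition. In that case $X_F$ is locally a product of normal crossing varieties near $H_i$, so it is slc there. All its components meet $H_i$, so it is reduced of dimension $n$. Proposition \ref{dom}, applied to the equation containing $\ell_i$, gives
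\begin{equation}\label{mild}
g(X_s\cap H_i)=V_s\quad\text{for every $s$ over $\ell$.}
\end{equation}

\begin{claim}\label{line}
A general line in $\Lambda$ consists of mild points.
\end{claim}

Consider the strata of $(P,H_1+\dots+H_m)$, including $P$ itself. By biduality, distinct strata have distinct dual varieties, and a general point of a dual hypersurface has a single point of tangency. So for $\ell$ outside a closed set $B\subset|H|$ of codimension at least two, the divisor of $\ell\ell_1\cdots\ell_m$ is snc away from at most one point. That point lies on at most $N$ of the $m\ge N+1$ divisors $H_i$. Hence $\ell$ is mild.

For general $\ell_\infty\in\langle\ell_1,\dots,\ell_N\rangle$, Bertini's theorem shows that the divisor is snc along $H_{N+1}$. So $\ell_\infty$ is mild too. As $\ell_0$ is general, the line joining $\ell_0$ and $\ell_\infty$ meets $B$ at most in $\ell_\infty$. This line consists of mild points, and Claim \ref{line} follows by openness.

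\begin{claim}\label{triv}
The bundle $\det W_r$ is numerically trivial on every irreducible closed set $\Lambda'\subset\pi^{-1}(\Lambda)$ which dominates $\Lambda$.
\end{claim}

Since $\det W_r$ is nef, we may cut $\Lambda'$ by general very ample divisors and assume it is generically finite over $\Lambda$. Use the affine coordinates
$$\ell=\ell_0+u_1\ell_1+\dots+u_N\ell_N .$$
Let $T$ be the normalization of a curve in $\Lambda'$ dominating a general line on which only $u_i$ varies.

For general $t\in T$, each component $Z$ of $X_t\cap H_i$ is cut out by $c$ of the linear factors, one of which is $\ell_i$. We have $\omega|_Z=\cO(K_Z+D_Z)$, where $D_Z$ is cut out by the remaining factors. Since $\ell$ is constant modulo $\ell_i$, the pair $(Z,D_Z)$ does not depend on $t$. By Proposition \ref{key} (1), $\rho$ gives a homomorphism
$$W_r|_T\longrightarrow\bigoplus_ZH^0\bigl(Z,r(K_Z+D_Z)\bigr)\otimes\cO_T$$
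on the whole projective curve $T$. It is generically injective by \eqref{mild} and \eqref{inj}. So the nef bundle $W_r|_T$ has degree zero.

Resolve the generically finite map $(u_1,\dots,u_N):\Lambda'\rat(\bP^1)^N$, and let $A$ be the pullback of $\cO(1,\dots,1)$. Then $A$ is nef and big, and $A^{N-1}$ is represented by a sum of curves of the kind just considered. Thus $c_1(W_r)\cdot A^{N-1}=0$, which proves Claim \ref{triv}.

Now let $\Gamma\subset\Lambda$ be a general line. An irreducible curve dominating $\Gamma$ lies in a component of $\pi^{-1}(\Lambda)$ dominating $\Lambda$. So $W_r$ has degree zero on it, by Claim \ref{triv}. On a curve mapping to a point of $\Gamma$, the bundle $W_r$ is trivial, by Claim \ref{line}, \eqref{mild} and Corollary \ref{const} (2). Hence Lemma \ref{crit} applies.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
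Assume $f$ is not birational and $\dim Y>0$. We show that $f$ extends to $M=\{F_1=\dots=F_{c-1}=0\}$. When $\dim Y<n$, the proof will not use the bound on $\sum d_i$. We may therefore repeat it with $M$ in place of $X$, until we reach a map $P\rat Y$. The closure of the graph of this map contains the graph of $f$. As $Y$ is not uniruled, Lemma \ref{defined} shows that it is defined at the generic point of $X$.

We use the family of \ref{setup}.

\begin{claim}\label{prod}
We may take $\cY=Y^{\min}\times S$.
\end{claim}

If $\dim Y=n$, this is Proposition \ref{iso}. Suppose $\dim Y<n$. Let $\Gamma$ be a general $j$-line and $T$ a component of the smooth curve $\pi^{-1}(\Gamma)$. The base locus $Z$ of $\Gamma$ is a general very ample divisor in a general $X_t$, so it dominates $Y_t$ (cf.~\cite[Proposition 5.3]{LLZ}).

Cutting $Z$ further, we get a smooth $Z'$ and a generically finite dominant map $Z'\times T\rat\cY_T$. By (V1) and (V3), it induces a generically injective homomorphism $W_r|_T\to H^0(Z',rK_{Z'})\otimes\cO_T$. So $\deg W_r|_T=0$, and Lemma \ref{crit} gives Claim \ref{prod}.

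From now on $Y$ denotes a resolution of $Y^{\min}$. Take $j=c$, a general $M$, and a component $S_M$. Write $\pi$ also for $S_M\to\bT_M$, and let $\phi:\cX_{S_M}\rat Y$ be the induced map. Consider the irreducible variety of pairs $(x,\Gamma)$, where $x\in M$ and $\Gamma\subset\bT_M$ is a line all of whose members contain $x$.

\begin{claim}\label{leaf}
For a general pair $(x,\Gamma)$, the map $\phi$ is constant on $\{x\}\times\pi^{-1}(\Gamma)$.
\end{claim}

Suppose first that $\dim Y<n$. The curve $\pi^{-1}(\Gamma)$ is smooth and connected, and we apply Lemma \ref{rigid} to the base locus $Z$ of $\Gamma$. To check its hypothesis when $h^1(P,\cO_P)=0$, note that then $h^1(X,\cO_X)=0$, so $Y$ is not a curve. Hence $\dim Z\ge2$, and $h^1(Z,\cO_Z)=0$ by the Lefschetz theorem.

Suppose now that $\dim Y=n$. Let $\Gamma_0\subset\bT_M$ be a split pencil, with fixed component $X'$. Put $C=\pi^{-1}(\Gamma_0)$. Then $C$ is connected, and $\cX_{S_M}$ is klt along $X'\times C$.

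Choose $s_0\in C$ and an admissible curve $(T,0)\to S_M$ through it. By Proposition \ref{dom}, $X'\not\subset\Bs$. By (V1) and (V3), $\ord_{X'}$ lies over an lc place of $(Y^{\min}\times T,Y^{\min}\times\{0\})$. The only such place is the divisor $Y^{\min}\times\{0\}$. So $\cX_T\rat Y$ restricts to a dominant map $\phi_0:X'\rat Y$.

Take $z\in X'$ very general, so that $y=\phi_0(z)$ lies on no rational curve. By Lemma \ref{defined}, $\phi$ is a morphism at $(z,s_0)$, and it restricts to $\phi_0$ on $X'\times\{s_0\}$. Let $C'\subset C$ be an irreducible curve through $s_0$. Since $h^1(X',\cO_{X'})=h^1(P,\cO_P)$, Lemma \ref{rigid} shows that $\phi$ equals $\phi_0\circ\mathrm{pr}_1$ on $X'\times C'$. By Lemma \ref{defined} again, $\phi$ is a morphism at $(z,s)$ for every $s\in C'$, and it restricts to $\phi_0$ on $X'\times\{s\}$. Continuing along chains of curves, we see that $\phi$ is a morphism along $\{z\}\times C$, with constant value $y$.

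Choose an affine neighbourhood of $y$. For all pairs $(x,\Gamma)$ in a Zariski neighbourhood of $(z,\Gamma_0)$, the map $\phi$ is defined on $\{x\}\times\pi^{-1}(\Gamma)$ and sends it into this affine set. Since $\pi^{-1}(\Gamma)$ is projective and connected, its image is a point. This proves Claim \ref{leaf}.

Two general members of $\bT_M$ through a general point $x$ span a line as in Claim \ref{leaf}. So $\phi(x,s)$ depends only on $x$, and $\phi$ factors through a rational map $M\rat Y$. Thus $f_s$ extends to $M$ for general $s\in S_M$. Such an $s$ can be chosen very general in $S$, and this completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor}}]
We have $h^1(P,\cO_P)=0$, and every variety dominated by $P$ is rationally connected. So (1) follows from Theorem \ref{main}.

For (2), let $Y\rat Z$ be the maximal rationally connected fibration. If $\dim Z>0$, then $Z$ is not uniruled \cite{GHS}. So a smooth model of $Z$ has pseudo-effective canonical divisor \cite{BDPP}. It then has a good minimal model: classically if $\dim Z\le3$, and by \cite{O1,O2} in general. The composite $X\rat Z$ is not birational, which contradicts (1).
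\end{proof}

\section{Further questions}

Corollary \ref{cor} (2) also disposes of \cite[Conjecture 5.2]{LLZ}, which was proposed as an inductive step towards Conjecture \ref{conj}: the maps considered there do not exist.

The inequality $\sum d_i\ge N+2$ is essential at two points of the proof. It makes the system $R$ very ample in Lemma \ref{hodge}, and it supplies the extra hyperplane in Claim \ref{line}. Both fail for Calabi--Yau complete intersections.

\begin{question}
Does Corollary \ref{cor} hold for $P=\bP^N$ and $\sum d_i=N+1$, when $n\ge2$?
\end{question}

This includes the problem on rational self-maps studied in \cite{Ch}.

The hypothesis on $h^1(P,\cO_P)$ enters only through Lemma \ref{rigid}. Without such a hypothesis that lemma fails, because of translations on abelian varieties. However, a translate of a map which extends to $P$ still extends.

\begin{question}
Does Theorem \ref{main} hold when $h^1(P,\cO_P)>0$ and $Y$ is not of general type?
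\end{question}

\end{document}
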